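\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\numberwithin{equation}{section}
\newcommand{\Cc}{\mathbf{C}}
\newcommand{\Zz}{\mathbf{Z}}
\newcommand{\Qq}{\mathbf{Q}}
\newcommand{\Fp}{\mathbf{F}}
\newcommand{\Qab}{\mathbf{Q}^{\mathrm{ab}}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\rad}{rad}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Characters of large order and independence of the zeros]
{Dirichlet characters of large order over function fields:
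irreducibility and independence of the zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{$L$-functions over finite fields, Grand Simplicity Hypothesis,
cyclotomic integers, bilinear forms, one-level density}
\subjclass[2020]{Primary 11M38; Secondary 11R18, 11T55, 11R58}

\begin{abstract}
We show that, for absolute constants $\delta>0$ and $q_0$, the
$L$-function of \emph{every} primitive Dirichlet character of
$\Fp_q[T]$, $q\geq q_0$, with conductor $Q$ of large degree and order at
least $|Q|^{1-\delta}$, is irreducible over the maximal abelian extension
of $\Qq$. The conductor is arbitrary, the field $\Fp_q$ may be fixed, and
the condition on the order holds for $100\%$ of all characters. We deduce
that the zeros of such an $L$-function are linearly independent over
$\Qq$ whenever their number is prime, and also for every character of
maximal order to a large prime modulus. For all $q$, each zero has degree
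$\gg\deg Q$ over the cyclotomic numbers, so none of these $L$-functions
vanishes at the central point. The proof uses no monodromy: we show that
a factorization would force the primes modulo $Q$ to resemble a product
set.
\end{abstract}

\maketitle

\section{Introduction}

The analysis of the Chebychev bias by Rubinstein and Sarnak~\cite{rs}
rests on the Grand Simplicity Hypothesis, which says that the
non-negative ordinates of the zeros of Dirichlet $L$-functions are
linearly independent over $\Qq$. It is not known for any single
$L$-function. Cha~\cite{cha} showed that a similar hypothesis governs
prime races in $\Fp_q[T]$. There the $L$-functions are polynomials, and
the question becomes one about algebraic numbers.

Kowalski~\cite{k} proved independence of the zeros for most curves in a
family with large monodromy. His proof goes through the irreducibility
and the Galois group of the zeta numerators, first studied by
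Chavdarov~\cite{chavdarov}. The method was extended to $L$-functions of
elliptic curves by Cha, Fiorilli and Jouve~\cite{cfj}, and to families of
characters by Perret-Gentil~\cite{pg}. These results have two limitations.
They require $q$ to be very large compared with the degree of the
$L$-function, whereas the true analogue of the classical problem has $q$
fixed and the conductor growing. And since they come from a sieve, they
do not say which members of the family are the good ones.

For fixed $q$, the work we know of concerns mostly weaker properties.
Low-lying zeros of Dirichlet $L$-functions are studied in~\cite{ampt}.
Non-vanishing at the central point is known for a positive proportion of
certain families of characters of fixed order~\cite{dfl}. It is also known
for $100\%$ of imaginary quadratic characters when $q\equiv1\pmod 8$, by
the work of Koymans, Pagano and Shusterman~\cite{kps}, following
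Ellenberg, Li and Shusterman~\cite{els}, who also obtain simple zeros for
special curves by congruences. Central vanishing does occur for
characters of small order~\cite{li,dl}.

We prove here that one condition on a character, that its order be large,
forces its $L$-function to be irreducible. Let $\chi$ be a primitive
Dirichlet character modulo a monic polynomial $Q\in\Fp_q[T]$ of degree
$n\geq1$. By Weil's theorem (see~\cite{rosen}), we have
$$
L(u,\chi)=\sum_{f\text{ monic}}\chi(f)u^{\deg f}=(1-u)^{\nu}L^*(u,\chi),
\qquad L^*(u,\chi)=\prod_{j=1}^N(1-\alpha_ju),
$$
with $|\alpha_j|=\sqrt q$. Here $\nu=1$ if $\chi$ is even (trivial on
$\Fp_q^\times$), $\nu=0$ if $\chi$ is odd, and $N=n-1-\nu$. Write
$\alpha_j=\sqrt q\,e^{2\pi i\theta_j}$. As in~\cite{k}, we say that
\emph{the zeros are independent} if $1,\theta_1,\ldots,\theta_N$ are
linearly independent over $\Qq$. Equivalently, there is no multiplicative
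relation among the $\alpha_j/\sqrt q$.

We begin with the most concrete case of our results.

\begin{proposition}\label{pr-1}
There is an absolute constant $q_0$ with the following property. Let
$q\geq q_0$ and let $n$ be large enough in terms of $q$. Then for every
irreducible $Q$ of degree $n$, and every character $\chi$ modulo $Q$ of
order $q^n-1$, the zeros of $L^*(u,\chi)$ are independent.
\end{proposition}

This comes from our main theorem, in which the conductor is arbitrary. We
write $\Qab$ for the field generated by all roots of unity.

\begin{theorem}\label{th-main}
There are absolute constants $\delta>0$, $c>0$, $n_0$ and $q_0$ with the
following property. Let $\chi$ be a primitive Dirichlet character of
$\Fp_q[T]$ with conductor of degree $n\geq n_0$, whose order $m$ satisfies
\begin{equation}\label{eq-order}
m\geq q^{(1-\delta)n}.
\end{equation}
\par
\emph{(1)} For any $q$, every $\alpha_j$ has degree $>cn>1$ over $\Qab$.
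In particular $L(q^{-1/2},\chi)\neq0$.
\par
\emph{(2)} If $q\geq q_0$, then $L^*(u,\chi)$ is irreducible over $\Qab$.
\end{theorem}

In case (2), all the zeros are therefore simple, and two such polynomials
which share a zero are equal. For multiplicative relations we obtain the
following.

\begin{theorem}\label{th-indep}
In the situation of Theorem~\emph{\ref{th-main}~(2)}, no quotient
$\alpha_i/\alpha_j$ with $i\neq j$ is a root of unity. If $N$ is prime,
the zeros of $L^*(u,\chi)$ are independent.
\end{theorem}

The condition~(\ref{eq-order}) is almost always satisfied, and this gives
results for the family of all Dirichlet characters.

\begin{corollary}\label{cor-all}
Fix $q\geq q_0$. Among the primitive characters with conductor of degree
$n$, the proportion for which $L^*(u,\chi)$ is reducible over $\Qab$ is
$\ll(\log n)^3/n$. For $N$ prime, among the primitive characters with
$\deg L^*(u,\chi)=N$, the proportion whose zeros are not independent is
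$\ll_q(\log N)^3/N$.
\end{corollary}

\begin{remark}
The exponent $1-\delta$ cannot be taken below $1/2$ in
Theorem~\ref{th-main}~(2); see Section~\ref{sec-examples}. Our $\delta$ is
very small and our $q_0$ very large, and we have not computed them. We do
not prove independence for composite $N$ beyond Proposition~\ref{pr-1},
nor joint independence for several characters. The method says nothing
about characters of bounded order, and so nothing about the hyperelliptic
families of~\cite{k}.
\end{remark}

Here is the idea of the proof. By~(\ref{eq-order}), the Galois conjugates
of $\chi$ form a large family of characters modulo $Q$, and a
factorization of one of their $L$-functions is shared by all. Let
$p_t(F)$ be the sum of the $t$-th powers of the inverse roots of a factor
$F$. When $t$ is somewhat larger than $\deg F$, Vaughan's identity writes
$p_t(F)$ as a short sum of products $xy$ of cyclotomic integers, of sizes
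about $q^{s/2}$ and $q^{(t-s)/2}$. By a theorem of Loxton, $x$ and $y$
are sums of about $q^s$ and $q^{t-s}$ roots of unity. On the other hand,
$p_t(L^*)$ is essentially a sum of $\chi(P)$ over the primes $P$ of degree
$t$. We show that these primes occupy a negligible part of any product
set of this size, as long as $t$ is somewhat smaller than $n$. This
excludes a splitting into two large factors. Small factors are excluded
by a positivity argument, which shows that every zero correlates with the
primes of some large degree.

Several ingredients have earlier sources. Averaging over Galois conjugates
is Rohrlich's method for non-vanishing~\cite{rohrlich} (see
also~\cite{kmn}). Dvornicich and Zannier~\cite{dz} applied Loxton's
theorem to Hilbert irreducibility over cyclotomic fields. The use of the
Fej\'er kernel follows Montgomery~\cite{montgomery}. The two ways of
passing from irreducibility to independence adapt arguments of
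Tankeev~\cite{tankeev} and Zarhin~\cite{zarhin} for abelian varieties
(see also~\cite{dkz}).

\medskip
\textbf{Notation.} Implied constants are absolute unless a subscript
indicates otherwise. We write $\mu_M$ for the group of $M$-th roots of
unity, $\omega(M)$ for the number of primes dividing $M$, and $\rad(M)$
for their product. We put $G=(\Fp_q[T]/Q)^\times$, and identify residue
classes with polynomials of degree $<n$. The set of monic irreducible
polynomials of degree $t$ not dividing $Q$ is $\PP_t$. Thus
$t|\PP_t|\leq q^t$ and $t|\PP_t|=q^t+O(q^{t/2}+n)$. A \emph{factor} of
$L^*=L^*(u,\chi)$ always has constant term $1$, and $p_t=p_t(L^*)$.

\section{Two algebraic criteria for independence}\label{sec-algebraic}

We first record what has to be added to irreducibility.

\begin{lemma}\label{lm-criteria}
Assume that $L^*$ is irreducible over $\Qab$ and that $N\geq3$. The zeros
are independent in each of the following cases.
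\par
\emph{(1)} The degree $N$ is prime, and neither $\alpha_1/\alpha_2$ nor
$q^{-N/2}\alpha_1\cdots\alpha_N$ is a root of unity.
\par
\emph{(2)} For some valuation $v$ of $\bar{\Qq}$ with $v(q)=1$, one
$\alpha_j$ has valuation $0$ and all the others have valuation $1$.
\end{lemma}

\begin{proof}
Let $R=\{(m_j)\in\Qq^N\mid\sum m_j\theta_j\in\Qq\}$. This space is spanned
by the multiplicative relations among the $\alpha_j/\sqrt q$. Since
$\sqrt q\in\Qab$, it is stable under the Galois group $\Gamma$ of $L^*$
over $\Qab$, which is transitive.

In case (1), $\Gamma$ contains an $N$-cycle. Under this cycle,
$\Qq^N\simeq\Qq[X]/(X^N-1)$ has only two minimal non-zero invariant
subspaces: the constant vectors and the vectors with sum zero. By
assumption $R$ contains neither, so $R=0$.

In case (2), any $(m_j)\in R$ satisfies
$\sum m_j(v(\sigma\alpha_j)-\frac12)=0$ for all $\sigma\in\Gamma$. By
transitivity, $m_i=\frac12\sum_jm_j$ for every $i$. As $N\neq2$, all $m_i$
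vanish.
\end{proof}

\section{Averages over a Galois orbit}\label{sec-orbit}

In Sections~\ref{sec-orbit} to~\ref{sec-proof}, $\chi$ satisfies
(\ref{eq-order}) for some $\delta\in(0,10^{-3})$. Statements involving a
parameter $\gamma\in(0,1/100]$ hold when $\delta$ is small enough in terms
of $\gamma$. We always assume that $n$ is large enough in terms of
$\gamma$ and $\delta$. None of these conditions depends on $q$. For
instance, the divisor bound gives
\begin{equation}\label{eq-omega}
2^{\omega(M)}\leq q^{\delta n}\qquad\text{if }\rad(M)\leq q^{4n}.
\end{equation}

We view an algebraic number $x\in\Cc$ as the random variable
$\sigma\mapsto\sigma(x)$ on $\Gal(\bar{\Qq}/\Qq)$, with Haar probability
measure. Its mean $\E(x)\in\Qq$ is the average of its conjugates, and we
write $\|x\|_r$ for its $L^r$-norm. In particular $\|x\|_\infty$ is the
largest modulus of a conjugate. Complex conjugation commutes with every
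$\sigma$ on $\Qab(\alpha_1,\ldots,\alpha_N)$, since it inverts roots of
unity and sends each conjugate $\beta$ of an $\alpha_j$ to $q/\beta$. Hence
$\|x\|_2^2=\E(x\bar x)$ on this field.

Integrality is used through the following consequence
of~\cite[Th.~1]{loxton}.

\begin{theorem}[Loxton]\label{th-loxton}
For every $\eps>0$, each algebraic integer $x\in\Qab$ is a sum of
$O_\eps(\|x\|_\infty^{2+\eps})$ roots of unity.
\end{theorem}

For a root of unity $\zeta$ of order $k$, put $\kappa(\zeta)=|\E(\zeta)|$.
This is $1/\varphi(k)$ if $k$ is squarefree, and $0$ otherwise. For all
roots of unity $\zeta$ and $\xi$, we have
\begin{equation}\label{eq-kappa}
\kappa(\zeta)\kappa(\xi)\leq\kappa(\zeta\xi),\qquad
\sum_{\eta\in\mu_M}\kappa(\xi\eta)\leq2^{\omega(M)}.
\end{equation}
Both are checked one prime $\ell$ at a time: $\kappa$ is multiplicative
over primary components, it is at most $1$, and its sum over the roots of
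unity of $\ell$-power order is $2$. Since $|\ker\chi|\leq q^{\delta n}$,
it follows that
\begin{equation}\label{eq-mass}
\sum_{g\in G}\kappa(\xi\chi(g))\leq q^{2\delta n}.
\end{equation}

Fix an inverse root $\alpha$ of $L^*$. Let $F$ be the irreducible factor
over $\Qab$ to which it belongs, and $d=\deg F$. By Galois invariance,
\begin{equation}\label{eq-cond}
\E(x\alpha^s)=d^{-1}\E(x\,p_s(F))\qquad(x\in\Qab,\ s\geq0).
\end{equation}
Applying Loxton's theorem to $p_s(F)$, we find roots of unity $\xi_i$,
depending on $s$, such that
\begin{equation}\label{eq-sparse}
|\E(\chi(g)\alpha^s)|\leq\sum_{i=1}^{R_s}\kappa(\xi_i\chi(g))
\quad\text{for all }g\in G,\qquad R_s\ll_\eps(nq^{s/2})^{2+\eps}.
\end{equation}
The same bound holds for $\bar\alpha^s$, with $\bar\xi_i$ in place of
$\xi_i$.

We define
$$
\Pi_t=\sum_{P\in\PP_t}\chi(P),\qquad X_t=-t\,\Pi_t\,\alpha^{-t},\qquad
Y_t=p_t\,\alpha^{-t}=\sum_{j=1}^N(\alpha_j/\alpha)^t.
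$$
The Euler product gives $p_t=-\nu-\sum_{\deg f=t}\Lambda(f)\chi(f)$. The
even powers of primes contribute at most $nq^{t/4}$, by Weil's theorem for
the non-trivial character $\chi^2$. The other proper powers contribute
$O(q^{t/3})$. Together they contribute at most $2q^{t/2}$ trivially. The
same is true for each conjugate of $\chi$, so
\begin{equation}\label{eq-explicit}
\|Y_t-X_t\|_\infty=q^{-t/2}\|p_t+t\Pi_t\|_\infty\ll\min(1,nq^{-t/6}).
\end{equation}

\begin{lemma}\label{lm-second}
For $\gamma n\leq t,t'\leq(1-\gamma)n$, we have
$\E(Y_t\bar Y_{t'})=t\,\mathbf{1}_{t=t'}+O(1/n)$.
\end{lemma}

\begin{proof}
By~(\ref{eq-explicit}) we may replace $Y$ by $X$. Assume $t\geq t'$. Then
$$
X_t\bar X_{t'}=tt'q^{-t}\sum_{P\in\PP_t}\sum_{P'\in\PP_{t'}}
\chi(P/P')\,\bar\alpha^{t-t'},
$$
and the terms $P=P'$ give the main term.

A given $g\in G$ equals $P/P'$ for at most $\max(1,q^{t+t'-n})$ pairs with
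$P\neq P'$. Indeed, fix one such pair. For any other pair $(P_1,P_1')$, the
polynomial $P_1P'-PP_1'$ is a multiple of $Q$ of degree $<t+t'$. It
determines $P_1$ modulo $P$, hence it determines the pair.

By~(\ref{eq-mass}) and~(\ref{eq-sparse}) with $\eps=\delta$, the terms
$P\neq P'$ therefore contribute at most
$$
n^2q^{-t}\cdot q^{t-t'+\delta n}\cdot q^{2\delta n}\max(1,q^{t+t'-n})
\leq n^2q^{(3\delta-\gamma)n}.\qedhere
$$
\end{proof}

For small $t$, we cannot afford to lose a factor $q^{\delta n}$. The next
proof avoids this loss by multiplying many short fractions together before
applying~(\ref{eq-mass}).

\begin{lemma}\label{lm-fourth}
For $1\leq H\leq n/20$ and any complex numbers $\psi(t)$ of modulus
$\leq1$, the random variable $\sum_{1\leq t\leq H}\psi(t)Y_t$ has
$L^4$-norm $\ll H+n^{3/4}$.
\end{lemma}

\begin{proof}
First suppose $q^t<n^{30}$, and let $l=\lfloor(n-1)/t\rfloor$. Products of
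$l$ primes of degree $t$ have degree $<n$. So the mean of
$|\sum_{P\in\PP_t}\chi'(P)|^{2l}$ over all characters $\chi'$ of $G$ is at
most $l!\,|\PP_t|^l\leq(lq^t/t)^l$. The character $\chi$ has
$\varphi(m)\geq q^{-2\delta n}|G|$ conjugates, hence
$$
\|X_t\|_4\leq\|X_t\|_{2l}\leq q^{\delta n/l}(tl)^{1/2}
\leq q^{2\delta t}n^{1/2}\leq n^{2/3}.
$$
There are $O(\log n)$ such $t$, and by~(\ref{eq-explicit}) they contribute
$O(n^{3/4})$.

For the other $t$ we may replace $Y_t$ by $X_t$. We split them into
blocks, and it suffices to prove that
\begin{equation}\label{eq-block}
\Bigl\|\sum_{U\leq t<1.1U}\psi(t)X_t\Bigr\|_4\ll U
\qquad\text{if }1\leq U\leq n/20,\quad q^U\geq n^{30}.
\end{equation}

For $j=1,2$, let $\mathcal{R}_j$ be the set of reduced fractions whose
numerator and denominator are each a product of $j$ primes from the sets
$\PP_t$ in this block. We claim that, for every root of unity $\xi$,
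\begin{equation}\label{eq-amplify}
\sum_{y\in\mathcal{R}_j}\kappa(\xi\chi(y))\leq16n^4q^{20\delta U}.
\end{equation}
Call the left-hand side $\Sigma$. Colour the primes red or blue at random.
For some colouring, the fractions with red numerator and blue denominator
contribute at least $\Sigma/16$. Let
$l=\lfloor n/(5U)\rfloor\geq n/(10U)$. In a product of $l$ such fractions
there is no cancellation, so each product comes from at most
$(2l)!^2\leq n^{4l}$ ordered tuples. Its numerator and denominator are
monic of degree $<n/2$, so distinct products are distinct in $G$. Hence
(\ref{eq-kappa}) and~(\ref{eq-mass}) give
$$
(\Sigma/16)^l\leq n^{4l}\sum_{g\in G}\kappa(\xi^l\chi(g))
\leq n^{4l}q^{2\delta n},
$$
which proves the claim.

Now expand the fourth power of~(\ref{eq-block}) as a sum over primes
$P_1,\ldots,P_4$ of degrees $t_1,\ldots,t_4$. Put $y=P_1P_2/(P_3P_4)$. The
terms with $y=1$ contribute at most
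$2(\sum_tt^2q^{-t}|\PP_t|)^2\ll U^4$. By~(\ref{eq-sparse}) with $\eps=1$,
any other term is bounded by
$$
n^4q^{-\max(t_1+t_2,\,t_3+t_4)}\sum_{i=1}^{R}\kappa(\xi_i\chi(y)),
\qquad R\ll n^3q^{3U/10},
$$
because $|t_1+t_2-t_3-t_4|\leq U/5$. Here the $\xi_i$ depend only on the
degrees. For given degrees, each $y\neq1$ lies in
$\mathcal{R}_1\cup\mathcal{R}_2$ and arises from at most $4q^{\max t_i}$
quadruples. Using~(\ref{eq-amplify}) and summing over the degrees, we find
that these terms contribute
$$
\ll n^{15}q^{-U+3U/10+20\delta U}\leq n^{15}q^{-U/2}\leq1.\qedhere
$$
\end{proof}

\section{Primes and product sets}\label{sec-product}

A product of two non-constant polynomials is never prime. The next
proposition is a robust form of this fact modulo $Q$. It does not involve
$\chi$. Norms of functions on finite sets are taken with respect to
counting measure.

\begin{proposition}\label{pr-product}
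There is $c_1=c_1(\gamma)>0$ with the following property. Let
$1\leq t\leq(1-\gamma)n$, and let $A,B\geq q^{\gamma n}$ satisfy
$AB\geq q^t$. Let $a,b$ be non-negative functions on $G$ with
$\|a\|_1,\|a\|_2^2\leq A$ and $\|b\|_1,\|b\|_2^2\leq B$. Then
$$
\sum_{\substack{x,y\in G\\ xy\in\PP_t}}a(x)b(y)
\leq q^{-c_1n}\bigl(A\|b\|_1+B\|a\|_1\bigr).
$$
\end{proposition}

We recall the basic facts on polynomial lattices (see~\cite{forney}). The
degree of a vector in $\Fp_q[T]^l$ is the largest degree of its entries. A
submodule $\mathcal{M}\subset\Fp_q[T]^l$ of rank $\rho$ has a
\emph{reduced} basis $w_1,\ldots,w_\rho$, that is, one for which
$\deg\sum f_iw_i=\max(\deg f_i+\deg w_i)$ for all polynomials $f_i$. The
integer $h(\mathcal{M})=\sum\deg w_i$ is the largest degree of a
$\rho\times\rho$ minor of any basis. Consequently, a submodule
$\mathcal{M}'$ of finite index satisfies
$q^{h(\mathcal{M}')}=[\mathcal{M}:\mathcal{M}']\,q^{h(\mathcal{M})}$.

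\begin{proof}
Let $l=\lceil8/\gamma^2\rceil$. For $\mathbf{y}=(y_1,\ldots,y_l)\in G^l$,
put
$$
V(\mathbf{y})=\{x\in G\mid xy_i\in\PP_t\text{ for all }i\}.
$$
By H\"older's inequality, the sum $\Sigma$ in the statement satisfies
\begin{equation}\label{eq-holder}
\Sigma^l\leq\|a\|_1^{l-1}\sum_{\mathbf{y}\in G^l}b(y_1)\cdots b(y_l)
\sum_{x\in V(\mathbf{y})}a(x).
\end{equation}
We consider only those $\mathbf{y}$ for which $V(\mathbf{y})$ is not
empty. For $x\in V(\mathbf{y})$, let $v_x\in\Fp_q[T]^l$ be the vector of
primes which represents $(xy_1,\ldots,xy_l)$. Let $\mathcal{M}'$ be the
module generated by the $v_x$, and $\rho$ its rank. Let $\mathcal{M}$ be
the intersection of $\Fp_q[T]^l$ with the $\Fp_q(T)$-span of
$\mathcal{M}'$, and put $h=h(\mathcal{M})$.

Fix $x_0\in V(\mathbf{y})$. Each $v_x$ is congruent modulo $Q$ to a
multiple of $v_{x_0}$. Since $\mathcal{M}\cap Q\Fp_q[T]^l=Q\mathcal{M}$, we
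get $\mathcal{M}'\subset\Fp_q[T]v_{x_0}+Q\mathcal{M}$. Thus
$[\mathcal{M}:\mathcal{M}']\geq q^{(\rho-1)n}$. Moreover $\mathcal{M}'$ is
generated by vectors of degree $t$, so the vectors in a reduced basis of it
have degree $\leq t$. Therefore
$$
h+(\rho-1)n\leq h(\mathcal{M}')\leq\rho t,
$$
which implies $\rho\leq1/\gamma$ and $h\leq n$. Counting the vectors of
degree $\leq t$ in $\mathcal{M}'$, we also obtain
\begin{equation}\label{eq-count}
|V(\mathbf{y})|\leq q^{\rho(t+1)-h(\mathcal{M}')}
\leq q^{t-h-(\rho-1)\gamma n+1/\gamma}.
\end{equation}

Call $\mathbf{y}$ \emph{special} if all the $y_i$ are equal, or if
$q^h\leq Bq^{-\gamma n/2}$. We claim that for all other $\mathbf{y}$,
\begin{equation}\label{eq-good}
|V(\mathbf{y})|\leq Aq^{-\gamma n/3}.
\end{equation}
If $\rho\geq2$, this follows from~(\ref{eq-count}) and $q^t\leq AB$.
Suppose that $\rho=1$ and that $V(\mathbf{y})$ contains two elements
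$x\neq x'$. Write $v_x=(P_i)$ and $v_{x'}=(P_i')$. Then $P_i\neq P_i'$, and
$P_iP_j'=P_jP_i'$ in $\Fp_q[T]$ for all $i,j$. Unique factorization gives
$P_i=P_j$, so all the $y_i$ are equal, contrary to assumption. Hence
$|V(\mathbf{y})|=1$, and~(\ref{eq-good}) holds again.

Next we count the special tuples. For given $\rho$, counting reduced bases
shows that at most $(n+1)^\rho q^{l\rho}(Bq^{-\gamma n/2})^l$ modules
$\mathcal{M}$ occur with $q^h\leq Bq^{-\gamma n/2}$. The tuple
$\mathbf{y}=x_0^{-1}v_{x_0}$ lies in the reduction of $\mathcal{M}$ modulo
$Q$, which has $q^{\rho n}$ elements. There are also at most $q^n$ constant
tuples. So the number of special tuples is at most
$$
q^{2n/\gamma}(Bq^{-\gamma n/2})^l\leq(Bq^{-\gamma n/4})^l.
$$

In~(\ref{eq-holder}), we apply the Cauchy--Schwarz inequality to the sum
over $x$ when $\mathbf{y}$ is not special, and to the sum over
$\mathbf{y}$ otherwise. This gives
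$$
\Sigma^l\leq q^{-\gamma n/6}\bigl(A\|b\|_1\bigr)^l
+\bigl(q^{-\gamma n/8}B\|a\|_1\bigr)^l.
$$
The proposition follows with $c_1=\gamma/(6l)$.
\end{proof}

We now translate this into a statement about cyclotomic integers. Call an
integer $M$ \emph{admissible} if $m\mid M$ and $\rad(M)\leq q^{4n}$.

\begin{corollary}\label{cor-bilinear}
Let $M$ be admissible, $t\leq(1-\gamma)n$ and $\gamma n\leq s\leq t-\gamma
n$. If $x,y\in\Zz[\mu_M]$ satisfy $\|x\|_\infty\leq q^{s/2+\delta n}$ and
$\|y\|_\infty\leq q^{(t-s)/2+\delta n}$, then
$$
|\E(xy\bar\Pi_t)|\leq q^{t-c_1n/2}.
$$
\end{corollary}

\begin{proof}
For $\zeta\in\mu_M$, put
$\hat x(\zeta)=\frac{\varphi(M)}{M}\E(x\bar\zeta)$. These are the Fourier
coefficients of the function on $\Zz/M\Zz$ which lists the conjugates of
$x$ on $(\Zz/M\Zz)^\times$ and vanishes elsewhere. Hence
$$
x=\sum_{\zeta\in\mu_M}\hat x(\zeta)\zeta,\qquad
\sum_\zeta|\hat x(\zeta)|^2\leq\|x\|_\infty^2\leq q^{s+2\delta n}.
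$$
By Loxton's theorem with $\eps=\delta$, $x$ is a sum of at most
$q^{s+4\delta n}$ roots of unity. By~(\ref{eq-omega})
and~(\ref{eq-kappa}), it follows that
$\sum_\zeta|\hat x(\zeta)|\leq q^{s+5\delta n}$. The same statements hold
for $y$, with $t-s$ in place of $s$. Now
$$
|\E(xy\bar\Pi_t)|\leq\sum_{\eta\in\mu_M}\kappa(\eta)\Sigma(\eta),\qquad
\Sigma(\eta)=\sum_{P\in\PP_t}\ \sum_{\zeta\xi=\eta\chi(P)}
|\hat x(\zeta)\hat y(\xi)|.
$$

Fix $\eta$. For $z$ in a set of representatives of $\mu_M/\mu_m$, define
functions on $G$ by
$$
a_z(g)=|\hat x(z\chi(g))|,\qquad b_z(g)=|\hat y(\eta z^{-1}\chi(g))|.
$$
If $\zeta=z\chi(g)$ and $\zeta\xi=\eta\chi(P)$, then
$\xi=\eta z^{-1}\chi(P/g)$. Therefore
$$
\Sigma(\eta)\leq\sum_z\sum_{gg'\in\PP_t}a_z(g)b_z(g').
$$
Let $A=q^{s+6\delta n}$ and $B=q^{t-s+6\delta n}$. Since
$|\ker\chi|\leq q^{\delta n}$, we have $\sum_z\|a_z\|_1\leq A$ and
$\|a_z\|_2^2\leq A$, and similarly for $b_z$ and $B$.
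Proposition~\ref{pr-product} gives $\Sigma(\eta)\leq2ABq^{-c_1n}$. Summing
over $\eta$, we obtain the bound $2q^{t+13\delta n-c_1n}$, which is enough
for $\delta\leq c_1/30$.
\end{proof}

\section{Application of Vaughan's identity}\label{sec-vaughan}

We first check that the factors of $L^*$ are defined over fields to which
Corollary~\ref{cor-bilinear} applies.

\begin{lemma}\label{lm-field}
If $F$ is an irreducible factor of $L^*$ over $\Qab$, there is an
admissible $M$ such that $F$ and $L^*/F$ lie in $\Zz[\mu_M][u]$.
\end{lemma}

\begin{proof}
Let $K=\Qq(\mu_m)$ and let $\alpha$ be an inverse root of $F$. Since
$\Qab/K$ is Galois, both polynomials have coefficients in the ring of
integers of $K'=K(\alpha)\cap\Qab$. Let $M$ be the least common multiple of
$m$ and the conductor of $K'$. Then $\rad(M)\leq mD$, where $D$ is the
product of the primes $\ell\nmid m$ which ramify in $K'$.

As $K'/\Qq$ is Galois, every prime of $K(\alpha)$ above such an $\ell$ has
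ramification index $e\geq2$, both over $\Qq$ and over $K$. It divides the
different of $K(\alpha)/K$ to order at least $e-1\geq e/2$. So $D$ divides
$f'(\alpha)^2$, where $f$ is the minimal polynomial of $\alpha$ over $K$.
Since $f'(\alpha)\neq0$ and $\|f'(\alpha)\|_\infty\leq(2\sqrt q)^n$, taking
norms gives $D\leq(4q)^n$. Hence $mD\leq q^{4n}$.
\end{proof}

The next proposition says that a factor of degree $d$ does not correlate
with primes of degree appreciably larger than $d$.

\begin{proposition}\label{pr-vaughan}
Let $M$ be admissible, and let $F\in\Zz[\mu_M][u]$ be a factor of $L^*$ of
degree $d\geq1$. Put $s=\lceil\gamma n\rceil$, and assume that
\begin{equation}\label{eq-loss}
2^d\binom{d+s}{d}\leq q^{\delta n}.
\end{equation}
Then $\E(p_t(F)\,\bar p_t)\ll q^t/n$ for $d+2s<t\leq(1-\gamma)n$.
\end{proposition}

\begin{proof}
Let $D=-uF'/F=\sum_{j\geq1}p_j(F)u^j$. Let $D_0$ and $I_0$ be the
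truncations to degree $\leq s$ of the power series $D$ and $1/F$. Since
$DF=-uF'$, we have the following form of Vaughan's
identity~\cite{vaughan}:
$$
D=D_0-uF'I_0-D_0FI_0+(D-D_0)(1-FI_0).
$$
The first three terms are polynomials of degree $\leq d+2s<t$. We can write
$1-FI_0=\sum_{j>s}r_ju^j$ with $r_j\in\Zz[\mu_M]$. Comparing coefficients
of $u^t$, we get
$$
p_t(F)=\sum_{s<j<t-s}p_j(F)\,r_{t-j}.
$$
All conjugates of the inverse roots have modulus $\sqrt q$, so
$$
\|p_j(F)\|_\infty\leq nq^{j/2},\qquad
\|r_j\|_\infty\leq q^{j/2}\,2^d\sum_{i=0}^s\binom{d+i-1}{i}
=q^{j/2}\,2^d\binom{d+s}{d}.
$$
By~(\ref{eq-loss}), Corollary~\ref{cor-bilinear} applies to each term, and
gives $|\E(p_t(F)\bar\Pi_t)|\leq nq^{t-c_1n/2}$. Together
with~(\ref{eq-explicit}), this yields
$$
\E(p_t(F)\bar p_t)\ll n^2q^{t-c_1n/2}+n^2q^{5t/6}\ll q^t/n.\qedhere
$$
\end{proof}

\section{Proof of Theorem~\ref{th-main}}\label{sec-proof}

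\begin{proof}[Proof of part \emph{(1)}]
Let $\gamma\leq1/100$ be a small absolute constant, to be chosen at the
end, and let $\delta$ be small enough in terms of $\gamma$. Choose
$c\in(0,\gamma]$ so small that $2^d\binom{2n}{d}\leq2^{\delta n}$ whenever
$d\leq cn$. Suppose that $\alpha=\alpha_1$ has degree $d\leq cn$ over
$\Qab$, and let $F$ be the corresponding factor. Then~(\ref{eq-loss})
holds, whatever the value of $q$. By~(\ref{eq-cond}), Lemma~\ref{lm-field}
and Proposition~\ref{pr-vaughan},
\begin{equation}\label{eq-mean}
\E(Y_t)=\E(\bar Y_t)=\frac{\E(p_t(F)\bar p_t)}{dq^t}\ll\frac1n
\qquad\text{for }4\gamma n<t\leq(1-\gamma)n.
\end{equation}
We will see that this forces the zeros near $\alpha$ to lie close to an
arithmetic progression, which is incompatible with Lemma~\ref{lm-second}.

Define random angles $\phi_j$ by $\sigma(\alpha_j/\alpha)=e^{i\phi_j}$.
Then $\phi_1=0$ and $Y_t=\sum_je^{it\phi_j}$. We use the Fej\'er kernels
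$$
K_H(\phi)=\Bigl(\frac{\sin(H\phi/2)}{H\sin(\phi/2)}\Bigr)^2
=\frac1H\sum_{|t|<H}\Bigl(1-\frac{|t|}{H}\Bigr)e^{it\phi}.
$$
Put $H=\lfloor(1-\gamma)n\rfloor$, $J=\lfloor n/25\rfloor$ and
$t_0=\lfloor n/4\rfloor$. Consider the random variables
$$
Z=\sum_{j=2}^NK_H(\phi_j),\qquad W=\sum_{j=1}^NK_J(\phi_j),\qquad
S=\sum_{j=1}^N(e^{iH\phi_j}-1)e^{-it_0\phi_j}K_J(\phi_j).
$$
The first two are non-negative. Since $K_H(0)=1$, we have
\begin{equation}\label{eq-z}
\E(Z)=\frac NH-1+\frac2H\sum_{0<t<H}\Bigl(1-\frac tH\Bigr)\E(Y_t)
\ll\gamma.
\end{equation}
Here we used Lemma~\ref{lm-fourth} for $t\leq4\gamma n$,
and~(\ref{eq-mean}) for the other terms. Lemma~\ref{lm-fourth} also gives
$\|W\|_4\ll1$.

We now bound $S$ from above. We have
$$
|e^{iH\phi}-1|=2H|\sin(\phi/2)|\,K_H(\phi)^{1/2},\qquad
|\sin(\phi/2)|\,K_J(\phi)^{1/2}\leq1/J.
$$
The term $j=1$ of $S$ vanishes, so the Cauchy--Schwarz inequality gives
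$|S|^2\ll ZW$. Trivially $|S|\leq2W$. Combining the two, we get
$|S|^2\ll Z^{2/3}W^{4/3}$. By H\"older's inequality and~(\ref{eq-z}),
\begin{equation}\label{eq-upper}
\|S\|_2^2\ll\E(Z)^{2/3}\,\E(W^4)^{1/3}\ll\gamma^{2/3},
\end{equation}
with an absolute implied constant.

For a lower bound, let $w_k=J^{-1}(1-|k|/J)$ for $|k|<J$. Then
$$
S=S_1-S_2,\qquad S_1=\sum_kw_kY_{H-t_0+k},\qquad
S_2=\sum_kw_k\bar Y_{t_0-k}.
$$
All indices lie between $n/5$ and $4n/5$. Let $\lambda=\sum w_k^2$. Since
$\sum w_k=1$, we have $\lambda\geq1/(2J)\geq12/n$. As $w_k=w_{-k}$,
Lemma~\ref{lm-second} gives
$$
\|S_1\|_2^2=\lambda(H-t_0)+O(1/n),\qquad
\|S_2\|_2^2=\lambda t_0+O(1/n).
$$
Since $H-t_0\geq0.7n$ and $t_0\leq n/4$, it follows that
$\|S\|_2\geq\|S_1\|_2-\|S_2\|_2\geq1$. This contradicts~(\ref{eq-upper})
if $\gamma$ is small enough.
\end{proof}

\begin{proof}[Proof of part \emph{(2)}]
Keep the constant $c$ from part (1), and now take $\gamma=c/4$. We decrease
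$\delta$ so that it is small enough for this new $\gamma$. This only
strengthens~(\ref{eq-order}), so part (1) remains true with the same $c$.
Let $q_0=8^{1/\delta}$. For $q\geq q_0$, the condition~(\ref{eq-loss})
holds for every $d\leq n$, since its left-hand side is at most
$2^{2d+s}\leq8^n$.

Suppose that $L^*=F_1F_2$ over $\Qab$, with $F_1$ irreducible and $F_2$
non-constant. By part (1), both factors have degree $>cn$. So both have
degree $<(1-4\gamma)n$. By Lemma~\ref{lm-field}, we can apply
Proposition~\ref{pr-vaughan} to both, with $t=\lfloor(1-\gamma)n\rfloor$.
We find
$$
\E(|p_t|^2)=\E(p_t(F_1)\bar p_t)+\E(p_t(F_2)\bar p_t)\ll q^t/n.
$$
But $\E(|p_t|^2)=q^t\,\E(|Y_t|^2)=q^t(t+O(1/n))$ by Lemma~\ref{lm-second}.
This contradiction finishes the proof.
\end{proof}

\section{Proofs of the independence statements}\label{sec-indep}

Let $C_j(\chi)$ be the coefficient of $u^j$ in $L(u,\chi)$, that is, the
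sum of $\chi(f)$ over monic $f$ of degree $j$. Note that
$C_{n-1}(\chi)=\pm\alpha_1\cdots\alpha_N$.

\begin{proof}[Proof of Theorem~\ref{th-indep}]
Suppose that $\alpha_i=\zeta\alpha_j$ for a root of unity $\zeta$. The
polynomials $L^*(u)$ and $L^*(\zeta u)$ are irreducible over $\Qab$ and
share a zero, so they are equal. Thus $p_t=\zeta^tp_t$ for all $t$. By
Lemma~\ref{lm-second}, $p_t\neq0$ for two consecutive values of $t$. Hence
$\zeta=1$, and $i=j$ since the zeros are simple.

Now let $N$ be prime, hence odd. By Lemma~\ref{lm-criteria}~(1), it remains
to exclude an equality $C_{n-1}(\chi)=\zeta q^{N/2}$ with $\zeta$ a root of
unity. The cyclotomic integer $\sqrt q$ is a sum of $O(q^{3/2})$ roots of
unity, by Theorem~\ref{th-loxton}. The monic polynomials of degree $n-1$
are distinct modulo $Q$. So~(\ref{eq-mass}) would give
$$
q^{(N+1)/2}=\E\bigl(\bar\zeta\sqrt q\;C_{n-1}(\chi)\bigr)
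\ll q^{3/2+2\delta n},
$$
which is false for large $n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr-1}]
Theorem~\ref{th-main}~(2) applies to $\chi$. Since $q>2$, the character is
odd and $N=n-1$. We will verify condition (2) of Lemma~\ref{lm-criteria}.

We first find $j$ with $0<j<n$ such that $k=1+(q-1)q^j$ is coprime to
$q^n-1$. As $n$ is large in terms of $q$, it is exactly divisible by a
prime power $r^a>q^2$. We try the values $j=in/r$ for $1\leq i<r$. Suppose
a prime $\ell$ divides both $q^n-1$ and one of the resulting $k$. Let
$x=q^{n/r}\bmod\ell$, so that $x^r=1$ and $(1-q)x^i=1$. We cannot have
$x=1$, since $\ell\nmid q$. So $x$ has order $r$, and $\ell$ determines
$i$. Moreover $r^a$ divides the order of $q$ modulo $\ell$, so
$\ell>q^2$. Finally, $\ell$ divides $(1-q)^r-1$, a non-zero integer of
absolute value at most $q^r$. There are therefore fewer than $r/2$ such
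primes, and one of the $r-1$ values of $i$ is suitable.

Fix a valuation $v$ of $\bar{\Qq}$ with $v(q)=1$, and embed the field
$\Fp_q[T]/Q$ in its residue field. Let $\tau$ be the image of $T$, and let
$\varpi$ be the Teichm\"uller character of $G$. The characters of order
$q^n-1$ are all Galois conjugate, and independence of the zeros is
preserved by conjugation. So we may assume that $\chi=\varpi^k$. With
$\tau'=\tau^{q^j}\neq\tau$, the reduction of $C_1(\chi)=-\sum\alpha_i$ is
$$
\sum_{b\in\Fp_q}(\tau+b)(\tau'+b)^{q-1}
=\sum_b(\tau'+b)^q+(\tau-\tau')\sum_b(\tau'+b)^{q-1}=\tau'-\tau\neq0.
$$
Hence some $\alpha_i$ has valuation $0$.

Let $\lambda(f)$ be the coefficient of $T^{n-1}$ in a residue class $f$,
and let $\psi$ be a non-trivial additive character of $\Fp_q$. Since $\chi$
is odd, the sum of $\bar\chi(f)$ over $\lambda(f)=0$ vanishes, and so
\begin{equation}\label{eq-gauss}
\sum_{f\in G}\bar\chi(f)\psi(\lambda(f))
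=C_{n-1}(\bar\chi)\sum_{b\in\Fp_q^\times}\bar\chi(b)\psi(b).
\end{equation}
Write $q=p^e$. Stickelberger's theorem~\cite[\S6.2]{washington} states that
a Gauss sum of $\varpi^{-k}$ over a finite field $\Fp$ of characteristic
$p$, with $0<k<|\Fp|-1$, has valuation $s_p(k)v(p)/(p-1)$. Here $s_p(k)$ is
the sum of the digits of $k$ in base $p$. In our case $s_p(k)=1+e(p-1)$,
and $\bar\chi$ restricts to $\varpi^{-1}$ on $\Fp_q^\times$. So
$v(C_{n-1}(\bar\chi))=ev(p)=1$.

The inverse roots for $\bar\chi$ are the algebraic integers $q/\alpha_i$.
Their valuations are non-negative with sum $1$, and one of them equals $1$.
So the others are $0$, as required.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-all}]
Choose a monic $Q$ of degree $n$ uniformly at random, and then a character
$\chi$ of $G$ uniformly at random. Let $m$ be the order of $\chi$ and $E$
the exponent of $G$. Let $d_1,\ldots,d_r$ be the degrees of the distinct
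primes dividing $Q$. Then
$$
E\geq\operatorname{lcm}_i(q^{d_i}-1)
\geq\prod_i(q^{d_i}-1)\prod_{i<j}q^{-\gcd(d_i,d_j)},
$$
and hence
$$
n-\log_qE\leq\Bigl(n-\sum_id_i\Bigr)+r+\sum_{i<j}\gcd(d_i,d_j).
$$
A given monic $f$ divides $Q$ with probability at most $q^{-\deg f}$. So
the three terms on the right have means $O(1)$, $O(\log n)$, and at most
$\sum_{d,d'\leq n}\gcd(d,d')/(dd')\ll(\log n)^3$.

For given $Q$, a prime power $\ell^j$ divides $E/m$ with probability at
most $\ell^{-j}$. So the mean of $\log_q(E/m)$ is at most
$\sum_{\ell\mid E}(\log_q\ell)/(\ell-1)\ll\log n$. By Markov's inequality,
(\ref{eq-order}) fails with probability $\ll(\log n)^3/n$. Each pair
$(Q,\chi)$ has probability at least $q^{-2n}$, so it fails for
$\ll q^{2n}(\log n)^3/n$ pairs.

The generating series of primitive characters is $(1-qu)^2/(1-q^2u)$. So
for $n\geq2$ there are $(1-1/q)^2q^{2n}$ of them with conductor of degree
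$n$. By M\"obius inversion, the proportion of even ones tends to
$1/(q-1)$. Both statements now follow from Theorems~\ref{th-main}
and~\ref{th-indep}.
\end{proof}

\section{Examples of factorizations and of relations}\label{sec-examples}

We end with two examples which limit possible extensions of these results.

\begin{example}
Let $q$ be odd. Let $\chi_0$ be an even character of $\Fp_q[X]$ with prime
conductor $Q_0$ of degree $k\geq3$ and order $(q^k-1)/(q-1)$. Put $X=T^2$,
and let $\chi$ be the composite of $\chi_0$ with the norm from $\Fp_q(T)$
to $\Fp_q(X)$. It has the same order as $\chi_0$, and its conductor
$Q_0(T^2)$ has degree $n=2k$. If $\eta$ is the quadratic character of the
extension, then
$$
L^*(u,\chi)=L^*(u,\chi_0)\,L^*(u,\chi_0\eta),
$$
and both factors are non-constant. So Theorem~\ref{th-main}~(2) is false
for every $\delta>1/2$. It would be interesting to know whether it holds
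for every $\delta<1/2$, and whether the condition $q\geq q_0$ can be
removed. In the proof of the theorem, that condition is used only to
ensure~(\ref{eq-loss}).
\end{example}

\begin{example}
Let $Q$ be irreducible and $\chi$ odd. It is classical that the Gauss sums
of $\chi$ and $\chi^p$ agree up to a root of unity. By~(\ref{eq-gauss}),
the products of the inverse roots of $L^*(u,\chi)$ and of $L^*(u,\chi^p)$
also agree up to a root of unity. In the situation of
Proposition~\ref{pr-1}, each of these two polynomials has independent
zeros, but their zeros are not jointly independent. A statement about all
characters modulo $Q$ at once has to allow for such relations between root
numbers.
\end{example}

\begin{thebibliography}{99}

\bibitem{ampt} J. Andrade, S. J. Miller, K. Pratt and M.-T. Trinh,
\emph{Zeros of Dirichlet $L$-functions over function fields},
arXiv:1404.2435.

\bibitem{cha} B. Cha, \emph{Chebyshev's bias in function fields},
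Compos. Math. 144 (2008).

\bibitem{cfj} B. Cha, D. Fiorilli and F. Jouve, \emph{Independence of the
zeros of elliptic curve $L$-functions over function fields},
arXiv:1502.05294.

\bibitem{chavdarov} N. Chavdarov, \emph{The generic irreducibility of the
numerator of the zeta function in a family of curves with large
monodromy}, Duke Math. J. 87 (1997).

\bibitem{dfl} C. David, A. Florea and M. Lal\'{\i}n, \emph{Nonvanishing of
$L$-functions associated to fixed order characters over function fields},
arXiv:2506.07815.

\bibitem{dl} R. Donepudi and W. Li, \emph{Vanishing of Dirichlet
$L$-functions at the central point over function fields},
arXiv:2012.15319.

\bibitem{dkz} T. Dupuy, K. Kedlaya and D. Zureick-Brown, \emph{Angle ranks
of abelian varieties}, arXiv:2112.02455.

\bibitem{dz} R. Dvornicich and U. Zannier, \emph{Cyclotomic Diophantine
problems (Hilbert irreducibility and invariant sets for polynomial maps)},
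Duke Math. J. 139 (2007).

\bibitem{els} J. Ellenberg, W. Li and M. Shusterman, \emph{Nonvanishing of
hyperelliptic zeta functions over finite fields}, arXiv:1901.08202.

\bibitem{forney} G. D. Forney, \emph{Minimal bases of rational vector
spaces, with applications to multivariable linear systems}, SIAM J.
Control 13 (1975).

\bibitem{kmn} R. Khan, D. Mili\'cevi\'c and H. Ngo, \emph{Non-vanishing of
Dirichlet $L$-functions in Galois orbits}, arXiv:1507.00111.

\bibitem{k} E. Kowalski, \emph{The large sieve, monodromy and zeta
functions of algebraic curves, II: independence of the zeros},
arXiv:0807.2118.

\bibitem{kps} P. Koymans, C. Pagano and M. Shusterman, \emph{Chowla's
non-vanishing conjecture over $\Fp_q(T)$}, arXiv:2609.11855.

\bibitem{li} W. Li, \emph{Vanishing of hyperelliptic $L$-functions at the
central point}, arXiv:1801.02873.

\bibitem{loxton} J. H. Loxton, \emph{On the maximum modulus of cyclotomic
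integers}, Acta Arith. 22 (1972), 69--85.

\bibitem{montgomery} H. L. Montgomery, \emph{The pair correlation of zeros
of the zeta function}, Proc. Sympos. Pure Math. 24, A.M.S., 1973.

\bibitem{pg} C. Perret-Gentil, \emph{Roots of $L$-functions of characters
over function fields, generic linear independence and biases},
arXiv:1903.05491.

\bibitem{rohrlich} D. Rohrlich, \emph{On $L$-functions of elliptic curves
and cyclotomic towers}, Invent. Math. 75 (1984).

\bibitem{rosen} M. Rosen, \emph{Number theory in function fields}, Grad.
Texts in Math. 210, Springer, 2002.

\bibitem{rs} M. Rubinstein and P. Sarnak, \emph{Chebyshev's bias},
Experiment. Math. 3 (1994).

\bibitem{tankeev} S. G. Tankeev, \emph{On cycles on abelian varieties of
prime dimension over finite or number fields}, Izv. Akad. Nauk SSSR Ser.
Mat. 47 (1983).

\bibitem{vaughan} R. C. Vaughan, \emph{Sommes trigonom\'etriques sur les
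nombres premiers}, C. R. Acad. Sci. Paris S\'er. A 285 (1977).

\bibitem{washington} L. Washington, \emph{Introduction to cyclotomic
fields}, 2nd ed., Grad. Texts in Math. 83, Springer, 1997.

\bibitem{zarhin} Yu. G. Zarhin, \emph{Abelian varieties of K3 type},
S\'eminaire de Th\'eorie des Nombres, Paris 1990--91, Birkh\"auser, 1993.

\end{thebibliography}

\end{document}
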